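\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.0in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{que}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{defin}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\newcommand{\fr}{Fra\"iss\'e }
\renewcommand{\phi}{\varphi}
\newcommand{\emb}[1]{\mathrm{Emb}(#1)}
\newcommand{\aut}[1]{\mathrm{Aut}(#1)}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\hG}{\widehat{G}}
\newcommand{\core}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\osc}{\mathrm{osc}}
\newcommand{\rk}{\mathrm{rk}}

\begin{document}
\title{Big Ramsey degrees, proximality, and completion flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

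\begin{abstract}
We give an exact dynamical description of big Ramsey degrees. To the automorphism group $G$ of any \fr structure $\bK$ we attach a canonical $G$-space, its \emph{proximal core}. When $G$ is Roelcke precompact, we show that $\bK$ has finite big Ramsey degrees iff the core is compact. In that case, the big Ramsey degree of a finite structure is the largest number of pairwise non-proximal ultrafilters on its embeddings into $\bK$. We then show that completion flows do not supply a universal object for every group: the general linear group of the countable vector space over $\mathbb{F}_2$ has no universal completion flow. This answers a question of Zucker. Finally, we prove that an $\omega$-categorical structure with finite big Ramsey degrees has finite thorn rank.
\end{abstract}

\section{Introduction, main definitions, and statements of theorems}

Color each ordered pair of distinct natural numbers according to whether it is increasing or decreasing. Both colors appear on every infinite set, and by Ramsey's theorem no finite coloring of such pairs can force more than two colors to appear. There is a local reason why the two colors survive. Fix a non-principal ultrafilter $\mathcal{U}$ on $\omega$. Let $p$ consist of the sets which contain $(a,b)$ for $\mathcal{U}$-most $a$ and then $\mathcal{U}$-most $b$, and let $q$ be the image of $p$ under the flip. For every injection $\eta:\omega\to\omega$, the ultrafilter $\eta p$ concentrates on increasing pairs and $\eta q$ concentrates on decreasing pairs. So there are two fixed places where we can find the two colors, whichever copy of $\omega$ we are given. Our first theorem says that this mechanism accounts for big Ramsey degrees in great generality.

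Recall that a countably infinite relational structure $\bK$ is a \emph{\fr structure} if every isomorphism between finite substructures extends to an automorphism. We write $G=\aut{\bK}$, with the topology of pointwise convergence, and $\hG=\emb{\bK}$ for the monoid of self-embeddings, which is the left completion of $G$. For finite $A\subseteq K$, we write $\bA$ for the induced substructure, $G_A$ for the pointwise stabilizer of $A$, and $H_A:=\emb{\bA,\bK}$. The monoid $\hG$ acts on $H_A$ by composition. All colorings in this paper use finitely many colors.

\begin{defin}
The \emph{big Ramsey degree} $R(A)$ is the least $\ell<\omega$ such that every coloring of $H_A$ takes at most $\ell$ values on $\eta H_A$ for some $\eta\in\hG$. If there is no such $\ell$, then $R(A)=\infty$. We say that $\bK$ has \emph{finite big Ramsey degrees} if $R(A)<\infty$ for every finite $A\subseteq K$.
\end{defin}

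The action of $\hG$ extends to the space $\beta H_A$ of ultrafilters on $H_A$. Given a coloring $\gamma$ of $H_A$ and $p\in\beta H_A$, let $\gamma(p)$ be the color whose class belongs to $p$. The first item below is the usual notion of proximality for this action.

\begin{defin}\mbox{}
\begin{enumerate}
\item Two ultrafilters $p,q\in\beta H_A$ are \emph{proximal} if for every coloring $\gamma$ of $H_A$ there is $\eta\in\hG$ with $\gamma(\eta p)=\gamma(\eta q)$.
\item The \emph{proximal degree} $P(A)\leq\infty$ is the supremum of the sizes of the finite subsets of $\beta H_A$ in which no two distinct points are proximal.
\end{enumerate}
\end{defin}

A bound on $R(A)$ asks us to control the colors of infinitely many embeddings at once. A bound on $P(A)$ asks only that among any sufficiently many ultrafilters, there be two whose colors can always be made equal.

We also need some topological dynamics. A \emph{$G$-flow} is a compact Hausdorff space with a continuous right $G$-action, and a \emph{factor} of a flow is its image under a continuous equivariant map. Every such action extends continuously to $\hG$. The \emph{greatest ambit} $S(G)$ is the inverse limit of the spaces $\beta H_A$, so it also carries a left action of $\hG$. A minimal idempotent $u$ in the enveloping semigroup of this left action collapses as many points as possible. We call $\core(G):=uS(G)$ the \emph{proximal core} of $G$. Its topology is described in Definition~\ref{CoreDef}. Up to isomorphism it does not depend on $u$.

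\begin{defin}[Zucker \cite{Z}]
A point $x$ of a $G$-flow is a \emph{completion point} if the orbit of $x\eta$ is dense for all $\eta\in\hG$. A \emph{completion flow} is a flow with such a point. A completion flow is \emph{universal} if all completion flows are factors of it.
\end{defin}

We now review the history of the problem. Kechris, Pestov, and Todor\v{c}evi\'c \cite{KPT} proved that the finite substructures of $\bK$ have the Ramsey property iff $G$ is extremely amenable. Zucker \cite{Z0} extended this by showing that the small Ramsey degrees are finite iff the universal minimal flow of $G$ is metrizable. The problem of finding a similar correspondence for big Ramsey degrees goes back to section 11 of \cite{KPT}. The notion introduced there, oscillation stability, describes degree one, and Hjorth \cite{Hj} showed that no non-trivial Polish group is oscillation stable.

The closest earlier result is the main theorem of \cite{Z}. A \emph{big Ramsey structure} is an expansion $\bK'$ of $\bK$ such that for each finite $A$, the coloring of $H_A$ by induced expansions uses exactly $R(A)<\infty$ colors, all of which appear on every $\eta H_A$. The orbit closure of such an expansion is a \emph{big Ramsey flow}. Zucker proved that any big Ramsey flow is the unique universal completion flow. Many big Ramsey structures have since been found; see \cite{BCD,Hu} and the surveys \cite{Dob,HZ}. However, this theorem goes only from combinatorics to dynamics, and it provides no object when some degree is infinite. Zucker asked whether every topological group has a universal completion flow \cite[Question 8.5]{Z}.

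Our main theorem gives a correspondence in both directions. The group $G$ is \emph{Roelcke precompact} iff $G_B$ has finitely many orbits on $H_A$ for all finite $A$ and $B$. This holds whenever $\bK$ is $\omega$-categorical, and in particular whenever the language is finite.

\begin{theorem}
\label{Main}
Let $\bK$ be a \fr structure such that $G=\aut{\bK}$ is Roelcke precompact. The following are equivalent.
\begin{enumerate}
\item $\bK$ has finite big Ramsey degrees.
\item No $\beta H_A$ contains an infinite set of pairwise non-proximal points.
\item $\core(G)$ is compact.
\end{enumerate}
When these hold, $R(A)=P(A)$ for every finite $A\subseteq K$. Furthermore, $\core(G)$ is then a metrizable subflow of $S(G)$, every completion flow is a factor of $\core(G)$, and every big Ramsey flow is isomorphic to $\core(G)$.
\end{theorem}

The proximal core is defined for every \fr structure. Our second theorem shows that the universal completion flow is not, so Zucker's question has a negative answer, even for oligomorphic groups.

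\begin{theorem}
\label{NoUCF}
Let $V$ be the vector space of countably infinite dimension over $\mathbb{F}_2$. The group $\mathrm{GL}(V)$ has two metrizable completion flows which are not factors of a common completion flow. In particular, $\mathrm{GL}(V)$ has no universal completion flow.
\end{theorem}

Theorem~\ref{Main} raises the question of what compactness of the core implies about $\bK$. Our last theorem gives a general restriction.

\begin{defin}
\label{RankDef}
A \emph{chain of length $n$} for a finite $A\subseteq K$ is a sequence of open subgroups $U_1\supseteq U_1'\supseteq U_2\supseteq U_2'\supseteq\cdots\supseteq U_n\supseteq U_n'$ of $G$ such that for each $i$, the index $[U_i:U_i']$ is infinite and the index $[U_i\cap G_A:U_i'\cap G_A]$ is finite. The \emph{rank} $\rk(A)$ is the supremum of the lengths of chains for $A$.
\end{defin}

In model-theoretic terms, $U_i$ fixes some parameters, and $U_i'$ also fixes an imaginary which is not algebraic over those parameters but becomes so once $A$ is added. For $\omega$-categorical structures this is the rank associated with thorn-forking; see \cite{Ons,Sim}. We will only use the definition above.

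\begin{theorem}
\label{Rosy}
Let $\bK$ be a \fr structure with Roelcke precompact automorphism group. If $\bK$ has finite big Ramsey degrees, then $\rk(A)<\infty$ for every finite $A\subseteq K$.
\end{theorem}

Infinite big Ramsey degrees were recently established for the atomless Boolean algebra \cite{BA} and for a dense tree \cite{CEW} by separate constructions. Theorem~\ref{Rosy} gives a common reason for such results.

The paper is arranged as follows. Section~\ref{BackgroundSection} collects background, and section~\ref{CoreSection} constructs the proximal core. Sections~\ref{MainSection}, \ref{UCFSection}, and \ref{RankSection} prove the three theorems and can be read independently of each other. Section~\ref{ExampleSection} gives examples of infinite rank, and section~\ref{QuestionSection} lists what remains open.

\section{Background}
\label{BackgroundSection}

\subsection{Ultrafilters and the greatest ambit}

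The material here can be found in section 2.3 of \cite{Z}; the description of $S(G)$ is due to Pestov \cite{Pe}. The letters $A$, $B$, $D$ denote finite subsets of $K$.

For $S\subseteq H_A$, the set $\overline{S}:=\{p\in\beta H_A:S\in p\}$ is clopen. We identify members of $H_A$ with principal ultrafilters. For $\eta\in\hG$, put $\eta^{-1}(S):=\{f\in H_A:\eta f\in S\}$, so that $S\in\eta p$ iff $\eta^{-1}(S)\in p$. We call $S$ \emph{large} if $\eta H_A\subseteq S$ for some $\eta\in\hG$. If $\eta^{-1}(S)$ is large, then so is $S$.

Write $H_A^B$ for the finite set of $f\in H_A$ with range in $B$. Each such $f$ induces a surjection $h\mapsto hf$ from $H_B$ to $H_A$, and we write $p\mapsto p\cdot f$ for its continuous extension $\beta H_B\to\beta H_A$. These \emph{dual maps} commute with the action of $\hG$.

The space $S(G)$ is the inverse limit of the $\beta H_A$ along the duals of the inclusions. Each projection $x\mapsto x(A)$ is onto. The right $G$-action is given by
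\begin{equation}
\label{RightAction}
(xg)(A)=x(B)\cdot g|_A\qquad\text{for any } B\supseteq g(A).
\end{equation}
We identify $\eta\in\hG$ with the point $(\eta|_A)_A$. For any flow $X$ and $x_0\in X$, the map $\eta\mapsto x_0\eta$ extends to a continuous equivariant map $\phi_{x_0}:S(G)\to X$.

\subsection{Enveloping semigroups}

Let $E$ be the closure of $\hG$ in $\prod_A(\beta H_A)^{\beta H_A}$. This is the enveloping semigroup of the left action, in the sense of Ellis. It is compact, it is closed under composition, and $e\mapsto ee'$ is continuous for each $e'\in E$. Since the dual maps are continuous and commute with $\hG$, they commute with $E$. Hence $E$ acts on $S(G)$ coordinatewise, and by (\ref{RightAction}) this action commutes with the right action of $G$. We need one standard fact about such semigroups; see chapters 1 and 2 of \cite{HS}.

\begin{fact}
\label{Ellis}
$E$ has a \emph{minimal idempotent}, i.e.\ an idempotent lying in a minimal left ideal. If $u$ is a minimal idempotent, then $uEu$ is a group with identity $u$.
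\end{fact}

We write $\hG_B$ for the set of $\eta\in\hG$ fixing $B$ pointwise, and $E_B$ for its closure in $E$.

\subsection{Block sequences}

Let $V$ have basis $\{e_i:i<\omega\}$ over $\mathbb{F}_2$, with coordinate functionals $e_i^*$. Put $V_n:=\langle e_0,\dots,e_{n-1}\rangle$ and $V^\times:=V\setminus\{0\}$. With the relations $x_1+\cdots+x_k=0$, the space $V$ is a \fr structure whose self-embeddings are the injective linear maps.

We identify a vector with its support, a finite subset of $\omega$. For $v,w\in V^\times$, write $v\prec w$ if $\max v<\min w$. A \emph{block sequence} is a $\prec$-increasing sequence, and a linear map $\sigma:V\to V$ is a \emph{block embedding} if $(\sigma e_i)_{i<\omega}$ is a block sequence. Every infinite-dimensional subspace contains an infinite block sequence. So for every $\eta\in\emb{V}$ there is $\theta\in\emb{V}$ such that $\eta\theta$ is a block embedding.

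\begin{fact}[Milliken \cite{Mil}, Taylor \cite{Tay}]
\label{MT}
For every coloring of the block sequences of length $n$, there is a block embedding $\sigma$ such that all block sequences of length $n$ in $\sigma V$ have the same color.
\end{fact}

\section{Proximality and the core}
\label{CoreSection}

In this section $\bK$ is an arbitrary \fr structure. Fix a minimal idempotent $u\in E$.

\begin{defin}
\label{CoreDef}
Put $\core_A:=u(\beta H_A)$. The \emph{proximal core} of $G$ is
\[
\core(G):=uS(G)=\{x\in S(G):x(A)\in\core_A\text{ for all }A\},
\]
topologized as the inverse limit of the \emph{discrete} sets $\core_A$.
\end{defin}

Both descriptions give the set of points fixed by $u$. This set is $G$-invariant, and (\ref{RightAction}) shows that the action on it is continuous. Each projection $\core(G)\to\core_A$ is onto. Therefore $\core(G)$ is compact iff every $\core_A$ is finite. In that case its topology is the one inherited from $S(G)$, and it is a metrizable subflow.

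\begin{lemma}\mbox{}
\label{CoreLemma}
\begin{enumerate}
\item Two points $p,q\in\beta H_A$ are proximal iff $ep=eq$ for some $e\in E$.
\item Every $e\in E$ is injective on $\core_A$. Hence the points of $\core_A$ are pairwise non-proximal.
\item $\core_A$ is finite iff $P(A)<\infty$, and then $|\core_A|=P(A)$.
\item $P(A)\leq R(A)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For item (1), consider the clopen sets $\{e\in E:\gamma(ep)=\gamma(eq)\}$, one for each coloring $\gamma$. They form a downward directed family, since any two colorings have a common refinement. Their intersection is $\{e:ep=eq\}$. Now use the compactness of $E$ and the density of $\hG$.

For item (2), Fact~\ref{Ellis} shows that $ueu$ permutes $\core_A$, and on $\core_A$ it agrees with $ue$.

Item (3) follows, since by item (1) the map $u$ sends any set of pairwise non-proximal points injectively into $\core_A$.

For item (4), let $p_1,\dots,p_k$ be pairwise non-proximal. Take a common refinement $\gamma$ of colorings witnessing this for each pair. For any $\eta\in\hG$, the colors $\gamma(\eta p_i)$ are distinct, and all of them appear on $\eta H_A$.
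\end{proof}

\begin{prop}
Up to equivariant homeomorphism, $\core(G)$ does not depend on the choice of $u$.
\end{prop}

\begin{proof}
Let $v$ be another minimal idempotent. By Lemma~\ref{CoreLemma}, $v$ maps $u(\beta H_A)$ injectively into $v(\beta H_A)$. This map is onto, because $vuv$ permutes $v(\beta H_A)$. These bijections commute with all dual maps, so they induce the required homeomorphism.
\end{proof}

\section{Proof of Theorem \ref{Main}}
\label{MainSection}

The main task is to reverse the inequality $P(A)\leq R(A)$. We will build a copy of $\bK$ with few colors as an infinite composition of embeddings. For this to converge, the embeddings must fix larger and larger finite sets. So we first show that finitely many ultrafilters can be compressed without moving a given finite set.

\begin{lemma}
\label{Pointed}
Suppose that $G$ is Roelcke precompact and all proximal degrees are finite. Then for all finite $A,B\subseteq K$ there is $t<\omega$ with the following property: for every finite $W\subseteq\beta H_A$, there is $e\in E_B$ with $|eW|\leq t$.
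\end{lemma}

\begin{proof}
Choose a finite $D\supseteq B$ such that $H_A^D$ meets every $G_B$-orbit of $H_A$. We show that $t:=P(D)\cdot|H_A^D|$ works.

Let $Q$ be the set of $h\in H_D$ which fix $B$ pointwise. Then $H_A$ is the union of the finitely many sets $Qf$ with $f\in H_A^D$. Given a finite $W\subseteq\beta H_A$, we can therefore write each $p\in W$ as $q_p\cdot f_p$ with $f_p\in H_A^D$ and $q_p\in\overline{Q}$.

Let $\gamma$ be a coloring of $H_A$. For each $b\in H_B$, choose $g_b\in G$ such that $g_b b$ is the inclusion of $B$. Define a coloring $\delta$ of $H_D$ by
\[
\delta(h):=\bigl(\gamma(g_{h|_B}\,h f)\bigr)_{f\in H_A^D}.
\]
There are at most $P(D)$ distinct ultrafilters $uq_p$. Approximating $u$, we find $\eta\in\hG$ such that $\delta(\eta q_p)$ takes at most $P(D)$ values as $p$ ranges over $W$. Put $\theta:=g_{\eta|_B}\,\eta$, so that $\theta\in\hG_B$. For $h\in Q$ we have $\delta(\eta h)=(\gamma(\theta hf))_f$. Hence $\gamma(\theta p)$ is the coordinate of $\delta(\eta q_p)$ indexed by $f_p$, and $\gamma$ takes at most $t$ values on $\theta W$.

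Thus the closed sets $\{e\in E_B:|\gamma(eW)|\leq t\}$ are non-empty. They form a downward directed family, so they have a common point $e$. Any $t+1$ distinct ultrafilters get distinct colors under some coloring, so $|eW|\leq t$.
\end{proof}

The next proposition is the heart of the proof. Using ultrafilters and proximality to build infinite monochromatic objects goes back to the proofs of Hindman's theorem by Galvin and Glazer (see \cite{HS}) and by Furstenberg and Weiss \cite{FW}. Here we proceed by transfinite induction, and the bounds from Lemma~\ref{Pointed} provide the compactness needed at limit stages.

\begin{prop}
\label{LocalGlobal}
Let $\bK$ be any \fr structure, and let $A\subseteq K$ be finite. Suppose that the conclusion of Lemma~\ref{Pointed} holds for $A$ and every finite $B$. Then every $S\subseteq H_A$ with $\core_A\subseteq\overline{S}$ is large.
\end{prop}

\begin{proof}
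Fix finite sets $\emptyset=B_0\subseteq B_1\subseteq\cdots$ with union $K$. Put $F_n:=H_A^{B_n}$, $\hG_n:=\hG_{B_n}$, and $E_n:=E_{B_n}$. The finite sets $F_n$ increase to $H_A$, and $\hG_n$ fixes $F_n$ pointwise. Let $t_n$ be a bound as in Lemma~\ref{Pointed} for $B_n$, chosen so that $t_n>|F_n|$.

For $n<\omega$ and each ordinal $\alpha$, define a family $\cL_n^\alpha$ of subsets of $H_A$ by recursion on $\alpha$:
\[
S\in\cL_n^\alpha\iff F_n\subseteq S\text{ and }\forall\xi<\alpha\ \exists\theta\in\hG_n\ \bigl(\theta^{-1}(S)\in\cL_{n+1}^\xi\bigr).
\]
These families decrease with $\alpha$, and $\cL_n^\alpha=\bigcap_{\xi<\alpha}\cL_n^\xi$ when $\alpha$ is a limit. They cannot decrease forever, so there is an ordinal $\lambda$ with $\cL_n^\lambda=\cL_n^{\lambda+1}$ for all $n$.

\medskip
\emph{Claim 1. Every $S\in\cL_0^\lambda$ is large.}

Put $S_0:=S$. Given $S_n\in\cL_n^\lambda=\cL_n^{\lambda+1}$, choose $\theta_n\in\hG_n$ with $S_{n+1}:=\theta_n^{-1}(S_n)\in\cL_{n+1}^\lambda$. Let $\eta_n:=\theta_0\cdots\theta_{n-1}$. Then $\eta_n^{-1}(S)=S_n\supseteq F_n$, and $\eta_{n+1}$ agrees with $\eta_n$ on $B_n$. So the $\eta_n$ converge to some $\eta\in\hG$ with $\eta F_n=\eta_nF_n\subseteq S$ for all $n$. This gives $\eta H_A\subseteq S$.

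\medskip
Call a non-empty finite set $W\subseteq\beta H_A$ \emph{$(n,\alpha)$-good} if every $S$ with $W\subseteq\overline{S}$ belongs to $\cL_n^\alpha$.

\medskip
\emph{Claim 2. For all $\alpha$ and $n$, there is an $(n,\alpha)$-good set of size at most $t_n$.}

We induct on $\alpha$, for all $n$ at once. For $\alpha=0$, take $F_n$ together with any one point.

Let $\alpha$ be a limit. For each $\xi$, let $Z^\xi\subseteq(\beta H_A)^{t_n}$ be the set of tuples whose entries form an $(n,\xi)$-good set. The complement of $Z^\xi$ is the union of the open sets $(\overline{S})^{t_n}$ with $S\notin\cL_n^\xi$, so $Z^\xi$ is compact. For $\xi<\alpha$ these sets are non-empty and decreasing. Hence their intersection, which is $Z^\alpha$, is non-empty.

For the successor step, let $W$ be $(n+1,\alpha)$-good, and choose $e\in E_n$ with $|eW|\leq t_n$. We check that $eW$ is $(n,\alpha+1)$-good. Suppose $eW\subseteq\overline{S}$. As $W$ is finite, this is an open condition on $e$, so there is $\theta\in\hG_n$ with $\theta W\subseteq\overline{S}$. Then $W\subseteq\overline{\theta^{-1}(S)}$, so $\theta^{-1}(S)\in\cL_{n+1}^\xi$ for all $\xi\leq\alpha$. In particular $F_n\subseteq F_{n+1}\subseteq\theta^{-1}(S)$, and since $\theta$ fixes $F_n$, we have $F_n\subseteq S$. Thus $S\in\cL_n^{\alpha+1}$.

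\medskip
To finish, let $W$ be $(0,\lambda)$-good, and suppose $\core_A\subseteq\overline{S}$. Then $uW\subseteq\overline{S}$, so $\eta W\subseteq\overline{S}$ for some $\eta\in\hG$. Therefore $\eta^{-1}(S)\in\cL_0^\lambda$. By Claim 1, $\eta^{-1}(S)$ is large, and hence so is $S$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
By Lemma~\ref{CoreLemma}, conditions (2) and (3) each say that all proximal degrees are finite, and this follows from (1).

Assume that all proximal degrees are finite. Given a coloring $\gamma$ of $H_A$, let $S$ be the union of the classes of the colors $\gamma(p)$ with $p\in\core_A$. Then $\core_A\subseteq\overline{S}$, so $S$ is large by Lemma~\ref{Pointed} and Proposition~\ref{LocalGlobal}. Hence $R(A)\leq|\core_A|=P(A)$. This proves (1), and with Lemma~\ref{CoreLemma} it gives $R(A)=P(A)$. We saw in section~\ref{CoreSection} that $\core(G)$ is now a metrizable subflow of $S(G)$.

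Next let $X$ be a flow with a completion point $x_0$. Suppose that $\phi_{x_0}(\core(G))\neq X$, and choose a closed neighborhood $N\neq X$ of $\phi_{x_0}(\core(G))$. The clopen sets $\{x\in S(G):S\in x(A)\}$ with $\core_A\subseteq\overline{S}$ form a downward directed family with intersection $\core(G)$. So one of them is contained in $\phi_{x_0}^{-1}(N)$. The corresponding $S$ is large; say $\eta H_A\subseteq S$. Then $x_0\eta G\subseteq N$, which is impossible for a completion point. So $X$ is a factor of $\core(G)$.

Finally, let $\bK'$ be a big Ramsey structure. By \cite[Proposition 5.1]{Z}, it is a completion point of its orbit closure $X$, so $\phi_{\bK'}$ maps $\core(G)$ onto $X$. Let $\gamma_A$ be the coloring of $H_A$ by the expansions induced from $\bK'$. By continuity, the restriction of the structure $\phi_{\bK'}(x)$ to $A$ is $\gamma_A(x(A))$. So $\gamma_A$ maps $\core_A$ onto a set of size $R(A)=|\core_A|$, and is therefore injective on $\core_A$. It follows that $\phi_{\bK'}$ is injective on $\core(G)$.
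\end{proof}

\section{Proof of Theorem \ref{NoUCF}}
\label{UCFSection}

In this section $G=\mathrm{GL}(V)$. We construct two completion flows $X$ and $Y$. The first records the block structure of $V$, and it forces any coloring which accompanies it in a completion point to be invariant under block embeddings. The second has no such invariant point with dense orbit.

We use two immediate consequences of the definition. Factor maps send completion points to completion points. Also, if $z$ is a completion point, then so is $z\eta$ for every $\eta\in\hG$.

\subsection{The flow of block structures}

Let $x_0$ be the total preorder on $V^\times\times\{-,+\}$ obtained by comparing the numbers $v^-:=\min v$ and $v^+:=\max v$. The monoid $\hG$ acts on the compact space of total preorders on this set by pullback. Let $X$ be the orbit closure of $x_0\sigma_0$, where $\sigma_0$ is the block embedding $e_i\mapsto e_{2i}+e_{2i+1}$.

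If $\sigma$ is a block embedding whose blocks $\sigma e_i$ all have at least two elements, then $x_0\sigma=x_0\sigma_0$. Given $\eta\in\hG$, choose $\theta$ so that $\eta\theta$ is a block embedding. Then $x_0\sigma_0\eta\theta=x_0\sigma_0$, so $X$ is a completion flow.

We view each $x\in X$ as a pair of maps $v\mapsto v^-$ and $v\mapsto v^+$ into a linear order. On any finite-dimensional subspace, $x$ agrees with some $x_0g$. Therefore the following hold.
\begin{enumerate}
\item[(a)] $v^-\leq v^+$ for every $v\in V^\times$.
\item[(b)] On a subspace of dimension $k$, each of the two maps takes exactly $k$ values.
\item[(c)] If $v_1^-,\dots,v_k^-$ are distinct, then $v_1+\cdots+v_k\neq0$ and $(v_1+\cdots+v_k)^-=\min_i v_i^-$. The same holds with $+$ and $\max$ in place of $-$ and $\min$.
\end{enumerate}
Write $v\prec_x w$ if $v^+<w^-$ in the sense of $x$.

\begin{lemma}
\label{Straighten}
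If $x$ is a completion point of $X$, then there is $\eta\in\hG$ such that $\prec_{x\eta}$ is either $\prec$ or its reverse.
\end{lemma}

\begin{proof}
For an infinite-dimensional subspace $W$, let $W^-$ and $W^+$ be the sets of values of the two maps on $W$. By (b), both are infinite. By (c), any infinite subset of $W^-$ equals $(W')^-$ for some infinite-dimensional $W'\subseteq W$, and similarly for $W^+$. So we may choose $W$ with $W^-=\{a_i:i<\omega\}$ and $W^+=\{c_j:j<\omega\}$, where each sequence is strictly monotone.

For each $k$, the same observation gives an infinite-dimensional $W'\subseteq W$ with $(W')^-\subseteq\{a_i:i\geq k\}$ and $(W')^+\subseteq\{c_j:j\geq k\}$. Since $x$ is a completion point, $W'$ contains vectors $v\prec_x w$. Hence there are $i,j\geq k$ with $c_j<a_i$. By (a), there are also $i,j\geq k$ with $a_i\leq c_j$.

If the sequences moved in opposite directions, one of these two inequalities would hold for all large $i$ and $j$, contradicting the other. If both increase, then each $c_j$ lies below some $a_i$, and we can choose $b_0\prec_x b_1\prec_x\cdots$ in $W$. If both decrease, then each $a_i$ lies above some $c_j$, and we can choose vectors $b_i$ with $b_{i+1}\prec_x b_i$ for all $i$. In either case, (c) shows that the linear map $\eta$ with $\eta e_i=b_i$ is as required.
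\end{proof}

\subsection{A flow built from oscillation}

A \emph{plane} is a two-dimensional subspace. Given a plane $\Pi\subseteq V$, form the sequence of functionals $(e_i^*|_\Pi)_{i<\omega}$ and delete the zeros. Let $\osc(\Pi)$ be the number of maximal constant runs in the remaining finite sequence. A block embedding only repeats terms and inserts zeros, so
\[
\osc(\sigma\Pi)=\osc(\Pi)\quad\text{for every block embedding }\sigma.
\]
Oscillation is a well-known source of unavoidable colorings; see \cite{Tod}, and \cite{LNPS} for vector spaces. We need to control it on all planes of a finite-dimensional space simultaneously.

\begin{lemma}
\label{Coding}
There is $F:\omega\to\omega$ with the following property. For every $n\geq2$ and every function $\psi$ from the planes of $V_n$ to $\omega$, there is an injective linear map $\tau:V_n\to V$ such that $\min\tau v=\min v$ for all non-zero $v\in V_n$, and $F(\osc(\tau\Pi))=\psi(\Pi)$ for all planes $\Pi\subseteq V_n$.
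\end{lemma}

\begin{proof}
There are countably many pairs $(n,\psi)$, and we treat them one at a time, defining finitely many values of $F$ for each. So it suffices, given $n$ and $N$, to find an injective $\tau$ which preserves minima and makes the numbers $\osc(\tau\Pi)$ distinct and greater than $N$.

We specify $\tau$ by listing its coordinates, which are functionals on $V_n$. Begin with $e_0^*,\dots,e_{n-1}^*$. This makes $\tau$ injective and ensures that it preserves minima. Enumerate all pairs of functionals on $V_n$ as $(\lambda_j,\mu_j)$ for $1\leq j\leq k$, and fix $M>N+n+k$. For each $j$ in turn, append the word $\lambda_j\mu_j$ repeated $2^jM$ times. All later coordinates are zero.

For a plane $\Pi\subseteq V_n$, let $I(\Pi)$ be the non-empty set of $j$ such that $\lambda_j|_\Pi$ and $\mu_j|_\Pi$ are linearly independent. Different planes give different sets. Indeed, if $w\in\Pi'\setminus\Pi$, there are two functionals which vanish at $w$ and are independent on $\Pi$, and these are dependent on $\Pi'$.

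Restricted to $\Pi$, the $j$-th appended segment has $2^{j+1}M$ runs if $j\in I(\Pi)$, and at most one run otherwise. The initial segment has at most $n$ runs, and concatenating the segments loses at most $k$ runs. Hence $\osc(\tau\Pi)$ is within $n+k$ of $M\sum_{j\in I(\Pi)}2^{j+1}$. By the choice of $M$, these oscillations are distinct and exceed $N$.
\end{proof}

Fix such an $F$. Consider the compact metrizable space of all functions $y$ which assign to each plane $\Pi$ a set $y(\Pi)\subseteq V^\times$. The action is given by $v\in(y\eta)(\Pi)$ iff $\eta v\in y(\eta\Pi)$. Let $Y$ be the orbit closure of the point $y_0$ defined by
\[
y_0(\Pi):=\{v\in V^\times:\min v=F(\osc(\Pi))\}.
\]

\begin{lemma}
The point $y_0$ is a completion point of $Y$.
\end{lemma}

\begin{proof}
Fix $\eta\in\hG$, and choose $\theta\in\hG$ so that $\sigma:=\eta\theta$ is a block embedding. Put $m_i:=\min\sigma e_i$. Given $n\geq2$, apply Lemma~\ref{Coding} to $\psi(\Pi):=m_{F(\osc(\Pi))}$, and extend the resulting $\tau$ to some $g\in G$. For every plane $\Pi$ and non-zero vector $v$ of $V_n$, we have
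\[
F(\osc(\sigma g\Pi))=m_{F(\osc(\Pi))}\qquad\text{and}\qquad\min\sigma gv=m_{\min v}.
\]
As the $m_i$ are distinct, $y_0\sigma g$ agrees with $y_0$ on $V_n$. Since $y_0\sigma g\in\overline{y_0\eta G}$ and $n$ is arbitrary, we get $y_0\in\overline{y_0\eta G}$.
\end{proof}

\begin{lemma}
\label{NotInvariant}
No point with dense orbit in $Y$ is fixed by all block embeddings.
\end{lemma}

\begin{proof}
Any two sets $y_0(\Pi)$ and $y_0(\Pi')$ are equal or disjoint. This is a closed invariant condition, so it holds for every point of $Y$.

Apply Lemma~\ref{Coding} with $n=6$ and with a function $\psi$ equal to $0$ on the planes of $\langle e_0,e_1,e_2\rangle$ and to $1$ on the planes of $\langle e_3,e_4,e_5\rangle$. This shows that for $y=y_0$ there are three-dimensional subspaces $C_0,C_1$ and non-zero vectors $v_0,v_1$ such that
\begin{equation}
\label{Pattern}
v_j\in y(\Pi)\iff i=j\qquad\text{for all $i,j<2$ and all planes }\Pi\subseteq C_i.
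\end{equation}
Now let $y\in Y$ have dense orbit. Then $y$ also satisfies (\ref{Pattern}) for some choice of the $C_i$ and $v_i$, say inside $V_N$. Assume towards a contradiction that $y$ is fixed by all block embeddings.

For a block sequence $\bar b=(b_0,\dots,b_{N-1})$, let $\sigma_{\bar b}:V_N\to V$ send $e_j$ to $b_j$. This map extends to a block embedding. So for fixed $i$, all the sets $y(\sigma_{\bar b}\Pi)$ with $\Pi\subseteq C_i$ contain $\sigma_{\bar b}v_i$. They are therefore equal to a single set $Z_i(\bar b)$.

Suppose that $\bar b$ and $\bar b'$ differ only in position $j$. Since $C_i$ has dimension three, it contains a plane on which $e_j^*$ vanishes. The maps $\sigma_{\bar b}$ and $\sigma_{\bar b'}$ agree on this plane, so $Z_i(\bar b)=Z_i(\bar b')$. Any two block sequences of length $N$ are connected by such changes: choose a third lying beyond both, and substitute its terms one at a time, starting from the last. So $Z_i:=Z_i(\bar b)$ is independent of $\bar b$.

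Let $w$ be the vector with support $\{N,2N,\dots,N^2\}$. For any non-zero $v\in V_N$, we have $w=\sigma_{\bar b}v$ for some $\bar b$. To see this, cut $w$ into consecutive non-empty pieces, one for each element of the support of $v$, and take the remaining $b_j$ to be suitably placed basis vectors outside $w$. Hence $w\in Z_0\cap Z_1$, and so $Z_0=Z_1$. But $v_0\in Z_0\setminus Z_1$ by (\ref{Pattern}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{NoUCF}]
Suppose that a flow $Z$ with a completion point $z$ has both $X$ and $Y$ as factors. Let $x\in X$ and $y\in Y$ be the images of $z$. By Lemma~\ref{Straighten}, after replacing $z$ with some $z\eta$, we may assume that $\prec_x$ is $\prec$ or its reverse. The pair $(x,y)$ is a completion point of the image of $Z$ in $X\times Y$.

Fix $n$. Color each block sequence $\bar b$ of length $n$ by the pullback of $y$ to $V_n$ along $e_j\mapsto b_j$. By Fact~\ref{MT}, there is a block embedding $\sigma$ such that this coloring is constant on the block sequences in $\sigma V$. Now let $\bar b$ be any block sequence of length $n$. Since $(x,y)$ is a completion point, there is $g\in G$ such that $(x,y)\sigma g$ agrees with $(x,y)$ on the span of $\bar b$. Agreement in the first coordinate shows that $\sigma g\bar b$ is a block sequence. Agreement in the second shows that it has the same color as $\bar b$.

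So all block sequences of length $n$ have the same color. As $n$ was arbitrary, $y$ is fixed by every block embedding. Since $y$ has dense orbit in $Y$, this contradicts Lemma~\ref{NotInvariant}.
\end{proof}

\section{Proof of Theorem \ref{Rosy}}
\label{RankSection}

We return to an arbitrary \fr structure $\bK$. A chain of length $n$ lets us choose a member of $H_A$ in $n$ widely separated stages. We interleave the stages of three such choices and use a bisection procedure to count them. The argument belongs to the family of oscillation arguments which includes \cite{Tod,BA,CEW}.

\begin{prop}
\label{ManyColors}
Suppose that $A$ has a chain of length $n\geq1$. Then there is a coloring of $(H_A)^6$ which takes at least $n$ values on $(\eta H_A)^6$ for every $\eta\in\hG$.
\end{prop}

\begin{proof}
Let the $U_i$ and $U_i'$ be as in Definition~\ref{RankDef}, and let $c$ bound the indices $[U_i\cap G_A:U_i'\cap G_A]$. The two index conditions force $G_A$ to have infinite index in $G$, so $H_A$ is infinite.

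Let $\Omega$ be the disjoint union of $H_A$ and the coset spaces $G/U_i$ and $G/U_i'$. This is a countable $G$-set with open stabilizers. So $\hG$ acts on it, and each $\eta\in\hG$ agrees on any finite subset of $\Omega$ with some member of $G$. Fix an injection $\nu:\Omega\to\omega$. For $s\in H_A$ and $t<\omega$, put
\[
J_t(s):=\{\nu(gU_i'):1\leq i\leq n,\ g\in G,\ g|_A=s,\ \nu(gU_i)\leq t\}.
\]
These sets increase with $t$. Once $s$ and $gU_i$ are given, $g$ is determined up to right multiplication by $U_i\cap G_A$. Therefore
\begin{equation}
\label{SizeBound}
|J_t(s)|\leq c(t+1).
\end{equation}

We now define the coloring. Given $(s_0,s_1,s_2,a,b,w)\in(H_A)^6$, set
\[
Q_0:=\{\nu(a),\nu(b)\},\qquad Q_{k+1}:=Q_k\cup\{\max(J_t(s_j)\cap[0,t')):t,t'\in Q_k,\ j<3\},
\]
where maxima of empty sets are omitted. Let
\[
\gamma(s_0,s_1,s_2,a,b,w):=|Q_{3n}\cap[0,\nu(w))|.
\]
The size of $Q_{3n}$ is bounded in terms of $n$, so $\gamma$ uses finitely many colors.

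\medskip
Fix $\eta\in\hG$. For each $i$, choose elements $g_{i,x}\in U_i$ for $x<\omega$ lying in distinct left cosets of $U_i'$. For $\bar x\in\omega^n$, put
\[
g_{\bar x}:=g_{1,x_1}\cdots g_{n,x_n},\qquad s(\bar x):=\eta g_{\bar x}|_A,
\]
\[
\alpha_i(\bar x):=\nu(\eta g_{\bar x}U_i),\qquad\alpha_i'(\bar x):=\nu(\eta g_{\bar x}U_i').
\]
Since the subgroups decrease, $\alpha_i$ depends only on $x_1,\dots,x_{i-1}$. Likewise $\alpha_i'$ depends only on $x_1,\dots,x_i$, and it is injective as a function of $x_i$. Moreover, $\alpha_i'(\bar x)\in J_t(s(\bar x))$ whenever $t\geq\alpha_i(\bar x)$.

Apply Ramsey's theorem to find an infinite $T\subseteq\nu(\eta H_A)$ with the following property. For distinct members $x_1<\cdots<x_n$ and $t<y<y'$ of $T$, the truth of the statement
\begin{equation}
\label{Meets}
J_t(s(\bar x))\cap[y,y')\neq\emptyset
\end{equation}
depends only on the relative order of these $n+3$ numbers.

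\medskip
\emph{Claim 1. If no $x_i$ lies between $y$ and $y'$, then (\ref{Meets}) fails.}

Suppose that it holds for such an order. Choose from $T$ the value of $t$ and of those $x_i$ which precede $y$. Next choose more than $c(t+1)$ disjoint intervals with endpoints in $T$, above these values. Finally choose the remaining $x_i$ above all the intervals. Then $J_t(s(\bar x))$ meets every interval, contradicting (\ref{SizeBound}).

\medskip
\emph{Claim 2. If $x_{i-1}<t<y<x_i<y'<x_{i+1}$, then (\ref{Meets}) holds.} Here the conditions on $x_0$ and $x_{n+1}$ are omitted.

It suffices to find one instance. Choose the numbers from $T$ in increasing order. Take $t\geq\alpha_i$, take $x_i$ so that $\alpha_i'\geq y$, and take $y'>\alpha_i'$.

\medskip
Now choose $y_0<z_1<y_1<\cdots<z_{3n}<y_{3n}$ in $T$. For $1\leq q\leq3n$, call $I_q:=[y_{q-1},y_q)$ a \emph{window}. For $j<3$, let $s_j:=s(\bar x)$, where $\bar x$ lists in order the $z_q$ with $q\equiv j\pmod 3$. Let $a,b\in\eta H_A$ satisfy $\nu(a)=y_0$ and $\nu(b)=y_{3n-1}$. Form the sets $Q_k$ from these five embeddings. The set $Q_0$ meets the first and last windows.

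Suppose that $t\in Q_k\cap I_p$ and $t'\in Q_k\cap I_q$, where $q\geq p+3$. Choose $r\in\{p+1,p+2\}$ with $r\not\equiv q\pmod3$, and let $j\equiv r\pmod 3$. We have
\[
J_{y_{p-1}}(s_j)\subseteq J_t(s_j)\subseteq J_{y_p}(s_j).
\]
The first set meets $I_r$ by Claim 2, and the last set misses $I_q$ by Claim 1. So $\max(J_t(s_j)\cap[0,t'))$ exists and lies in a window strictly between $I_p$ and $I_q$.

Consequently, whenever $Q_k$ misses two consecutive windows, $Q_{k+1}$ meets a new window. It follows that $Q_{3n}$ does not miss two consecutive windows, so it meets at least $n$ of them. As $w\in\eta H_A$ varies so that $\nu(w)$ runs through $y_1,\dots,y_{3n}$, the color $\gamma(s_0,s_1,s_2,a,b,w)$ takes at least $n$ values.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Rosy}]
Fix $A$. Roelcke precompactness implies, by induction on $k$, that $G$ has finitely many orbits on $(H_A)^k$. Let $\bar f_1,\dots,\bar f_\ell$ represent the orbits on $(H_A)^6$, and let $D$ be a finite set containing all their ranges. Every member of $(H_A)^6$ has the form $h\bar f_i$ with $h\in H_D$.

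Given a coloring $\gamma$ of $(H_A)^6$, color $h\in H_D$ by $(\gamma(h\bar f_i))_{i\leq\ell}$. For some $\eta\in\hG$, this coloring takes at most $R(D)$ values on $\eta H_D$. Then $\gamma$ takes at most $\ell R(D)$ values on $(\eta H_A)^6$. By Proposition~\ref{ManyColors}, we get $\rk(A)\leq\ell R(D)$.
\end{proof}

\section{Examples of infinite rank}
\label{ExampleSection}

Each structure below is $\omega$-categorical, and we make it a relational \fr structure by naming the orbits on tuples. In each case a singleton $A=\{a\}$ has chains of every length. So by Theorems~\ref{Rosy} and \ref{Main}, some big Ramsey degree is infinite and the proximal core is not compact.

\subsection{The atomless Boolean algebra}

Fix $a\neq0,1$, and choose disjoint $b_1,\dots,b_n$ with $0<a\wedge b_i<b_i$. Let $U_i$ be the stabilizer of $b_1,\dots,b_n$ and of the elements $a\wedge b_j$ with $j<i$. Let $U_i'$ be the subgroup which also fixes $a\wedge b_i$. Automorphisms supported on $b_i$ show that $[U_i:U_i']$ is infinite, while $U_i\cap G_A=U_i'\cap G_A$. This recovers the fact, proved in \cite{BA}, that the atomless Boolean algebra does not have finite big Ramsey degrees.

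\subsection{Dense trees}

Let $\bK$ be the \fr limit of the leaf sets of finite rooted binary trees, with the ternary relation which compares meets. The branching nodes are imaginaries of $\bK$. Choose leaves $a,b_1,\dots,b_n$ with $a\wedge b_1<\cdots<a\wedge b_n$. Let $U_i$ fix $b_1,\dots,b_i$, and let $U_i'$ also fix the node $a\wedge b_i$. This node has infinite $U_i$-orbit, since it can slide along the branch leading to $b_i$. It is fixed by $U_i\cap G_A$. For $i<n$ it equals $b_i\wedge b_{i+1}$, so $U_{i+1}\subseteq U_i'$.

\subsection{Generic families of equivalence relations}

Consider finite structures consisting of points and parameters, where each parameter $b$ determines an equivalence relation $\sim_b$ on the points. In the \fr limit, fix a point $a$ and distinct parameters $b_1,\dots,b_n$. Let $U_i$ fix these parameters and the $\sim_{b_j}$-class of $a$ for each $j<i$. Let $U_i'$ also fix the $\sim_{b_i}$-class of $a$. By genericity $[U_i:U_i']$ is infinite, and again $U_i\cap G_A=U_i'\cap G_A$.

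\section{Connections and questions}
\label{QuestionSection}

In the proof of Theorem~\ref{Main}, Roelcke precompactness is used only in Lemma~\ref{Pointed}. That lemma is also the only place where bounding $R(A)$ requires the proximal degrees of other finite sets. We do not know whether either assumption is needed.

\begin{que}
Does $R(A)=P(A)$ hold for every finite subset $A$ of every \fr structure?
\end{que}

The group in Theorem~\ref{NoUCF} has an infinite big Ramsey degree, since $\osc$ is unbounded and each of its values appears in every infinite-dimensional subspace. Our results do not decide whether an infinite degree always produces a non-metrizable completion flow, which is Question 8.7 of \cite{Z}. For $\omega$-categorical structures, Theorem~\ref{NoUCF} suggests another way in which completion flows might detect infinite degrees.

\begin{que}
Let $\bK$ be $\omega$-categorical, and suppose that $\aut{\bK}$ has a universal completion flow. Must $\bK$ have finite big Ramsey degrees?
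\end{que}

The converse of Theorem~\ref{Rosy} is false, as the vector space $V$ has finite rank. However, $V$ is not homogeneous in a finite relational language. The work of Simon \cite{Sim} suggests a setting in which rank may be the only obstruction.

\begin{que}
Let $\bK$ be an NIP \fr structure in a finite relational language. If $\bK$ has finite rank, does it have finite big Ramsey degrees?
\end{que}

\end{document}
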